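\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\fr}{\mathfrak}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lr}[1]{\langle #1\rangle}

\begin{document}

\title[Positive curvature and large symmetry]{Pulling back linear actions and the diffeomorphism type of positively curved manifolds with large symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed positively curved manifold is equivariantly diffeomorphic to a linear quotient of a sphere if its isometry group has more than ten times its dimension, or if its dimension is large compared with its cohomogeneity. This improves Wilking's classification from tangential homotopy equivalence to diffeomorphism, with larger constants. We end with an application to exotic spheres.
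\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold is \emph{positively curved} if all its sectional curvatures are positive. It is now known that this condition does not determine the differentiable structure of a sphere. Gromoll and Meyer \cite{GM} obtained an exotic 7-sphere as a quotient by $S^3$, and Speran\c ca \cite{Sp} pulled their construction back to dimensions 8 and 10. He, Liu and Yau \cite{HLY} constructed positively curved metrics on all exotic 7-spheres, and their method applies to the other $S^3$-quotients of this kind \cite{DHZ,GG}. The paper \cite{Sp} also contains models of the Kervaire spheres in which $S^3$ is replaced by $O(n)$ or $U(k)$. These have very large symmetry groups, and one is led to ask whether an exotic structure can carry positive curvature and large symmetry at the same time.

The main general results on large symmetry are due to Wilking \cite{Wi}. Let $M^n$ be closed, simply connected, positively curved and not homogeneous. He proved that $M$ is tangentially homotopy equivalent to a rank one symmetric space if its isometry group has dimension at least $2n-6$, or if it has cohomogeneity $c$ and $n\geq 18(c+1)^2$. This conclusion holds for every exotic sphere, so it does not answer the question. Classifications up to diffeomorphism have been obtained for special kinds of actions: torus actions of maximal rank \cite{GS1}, fixed point homogeneous actions \cite{GS2}, cohomogeneity one actions \cite{Ve,GWZ} and polar actions \cite{FGT}.

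The purpose of this paper is to determine the differentiable structure, and the action, in general. We show that if the isometry group has dimension greater than $10n$, or if $n\geq 72(c+1)(c+22)$, then $M$ is \emph{equivariantly diffeomorphic} to a quotient of a round sphere with a linear action (Theorem \ref{thm large}). In the simply connected case $M$ is the standard sphere or a standard complex or quaternionic projective space. In particular, each fixed cohomogeneity allows positively curved exotic spheres in only finitely many dimensions.

As in \cite{Wi}, the problem reduces to actions of a classical group whose principal isotropy group contains a block (Theorem \ref{thm block}), and we study the fixed point set of a block. Topologists have long described such actions as pullbacks of a linear model; see \cite{HH,Br,Da}. The smooth structure is encoded in the map along which one pulls back. Our new observation is that the Killing fields provide a canonical such map, and that positive curvature forces it to be a \emph{submersion} after normalization. The reason is that certain gradients make obtuse angles with each other. A submersion leaves no room for twisting, and the classification follows without surgery theory or any homotopy classification.

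Our numerical hypotheses are stronger than Wilking's, and we need blocks of size 7 where size 3 suffices for him. We do not decide what happens in between.

\section{Linear Actions and Large Isometry Groups}

Throughout, $M$ is a closed connected manifold of positive sectional curvature, and $S(\mathcal V)$ is the unit sphere of a Euclidean space $\mathcal V$. Suppose that a closed subgroup $L\subset O(\mathcal V)$ acts freely on $S(\mathcal V)$. We call an action on $S(\mathcal V)/L$ \emph{linear} if each of its transformations is induced by an orthogonal map normalizing $L$. The group $L$ has rank at most one, so $\dim L\leq 3$. If the sphere and the quotient are simply connected, then $L$ is trivial, $S^1$ or $S^3$, and the quotient is a standard sphere or a standard complex or quaternionic projective space.

Let $\K$ be $\R$, $\mathbb C$ or $\mathbb H$, and let $G$ be $SO(d)$, $SU(d)$ or $Sp(d)$ accordingly. Scalars act on $\K^d$ from the right. For a subspace $A\subset\K^d$, we write $U(A)$ for its full group of $\K$-linear isometries. The \emph{block} $G(A)$ consists of the elements of $G$ that are the identity on $A^\perp$. Its \emph{size} is $\dim_\K A$, and its \emph{standard representation} is $A$, regarded as a real representation.

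The group $G$ acts on $\Hom_\K(\K^d,\K^j)$ by $y\mapsto yg^{-1}$, commuting with the action of $U(\K^j)$ by composition. Every $y$ is fixed by the block $G(\ker y)$, of size at least $d-j$. The next theorem says that all positively curved actions with a large block come from this representation.

\begin{theorem}\label{thm block}
Suppose that $G$ acts isometrically and nontrivially on $M$, and that a principal isotropy group contains a block of size $7$. Let $C$ be a compact connected group of isometries commuting with $G$. Then $M$ is $G\times C$-equivariantly diffeomorphic to
\begin{equation}\label{eq model}
S\big(W\oplus\Hom_\K(\K^d,\K^j)\big)/L
\end{equation}
with a linear action. Here $j\geq1$, $L$ is a closed subgroup of $U(\K^j)$, $W$ is an orthogonal representation of $L$ on which $G$ acts trivially, and $L$ acts freely on the sphere.
\end{theorem}

The case $j=1$ is closely related to the theorem of Grove and Searle on fixed point homogeneous manifolds \cite{GS2}. In Section \ref{sec blocks} we deduce the following.

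\begin{theorem}\label{thm large}
Let $I$ be the identity component of the isometry group of $M^n$ and let $c=\dim M/I$. Assume one of the following:
\begin{itemize}
\item[(a)] $\dim I>10n$;
\item[(b)] $\rank I>49(c+1)$;
\item[(c)] $n\geq72(c+1)(c+22)$.
\end{itemize}
Then the action of $I$ on $M$ is equivariantly diffeomorphic to a linear action. If $M$ is simply connected, it is diffeomorphic to $S^n$, $\mathbb CP^{n/2}$ or $\mathbb HP^{n/4}$.
\end{theorem}

We write $X_\xi$ for the Killing field of a Lie algebra element $\xi$. If $X$ and $Y$ are commuting Killing fields, all inner products of their covariant derivatives are constant along both flows. The definition of the curvature tensor then gives the well-known identity
\begin{equation}\label{eq commuting}
\lr{R(X,Y)Y,X}=|\nabla_XY|^2-\lr{\nabla_XX,\nabla_YY}.
\end{equation}
We also use freely the slice theorem and the existence of equivariant embeddings in representations \cite{Br}.

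\section{Pulling Back the Linear Model}

In this section and the next we assume the hypotheses of Theorem \ref{thm block}. We first build a map to the linear model out of Killing fields, and then use curvature to control its derivative. For $u,v\in\K^d$ put $u\wedge v=uv^*-vu^*$. This lies in $\fr g$ when $u\perp v$.

\subsection{A bundle and a section}

Choose a principal point $p_0$ and a 5-dimensional subspace $A_0$ of a 7-dimensional subspace whose block fixes $p_0$. Set
\[B=G(A_0),\qquad D=A_0^\perp,\qquad Q=\{g\in G~|~gA_0=A_0\}.\]
Restriction to $D$ identifies $Q/B$ with $U(D)$.

Let $N$ be the component of the fixed point set of $B$ that contains $p_0$. It is compact, totally geodesic and $C$-invariant. It is also $Q$-invariant: $Q$ is connected unless $\K=\R$, and in that case both of its components contain elements fixing $p_0$. Thus $U(D)\times C$ acts on $N$. The group $G_{p_0}$ acts trivially on the normal space of the principal orbit $Gp_0$. Hence $N$ contains the geodesics normal to this orbit at $p_0$, and therefore meets every $G$-orbit.

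The $B$-module $\fr g/\fr b$ is a sum of trivial and standard representations, so the same is true of $T_{p_0}M$. Since $N$ is connected, its normal space at every point is a sum of $j$ standard representations, for a fixed $j$. For $p\in N$, define
\[E_p=\{\text{real linear $B$-equivariant maps } e:A_0\to T_pM\}.\]
These spaces form a Hermitian $\K$-vector bundle $E\to N$ of rank $j$, with $(e\lambda)(u)=e(u\bar\lambda)$ and $|e|=|e(u)|$ for any unit vector $u$. The Levi-Civita connection induces a Hermitian connection on $E$. The group $Q\times C$ acts by $(qe)(u)=q_*e(q^{-1}u)$, where $C$ acts trivially on $\K^d$. Since $B$ acts trivially, this is an action of $U(D)\times C$.

Our main object is the section $s$ of $\Hom_\K(D,E)$ given by
\begin{equation}\label{eq section}
s_p(v)(u)=X_{u\wedge v}(p),\qquad v\in D,\ u\in A_0.
\end{equation}
It satisfies $s_{qp}(qv)=q\,s_p(v)$ for $q\in U(D)\times C$. Put $A_p=A_0\oplus\ker s_p$.

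\begin{lem}\label{lem local}
Let $p\in N$ and $l=\dim_\K A_p$.
\begin{itemize}
\item[(a)] The block $G(A_p)$ fixes $p$, and the isotropy algebra $\fr g_p$ preserves $A_p$.
\item[(b)] As a $G(A_p)$-module, $T_pM$ is the sum of a trivial representation and $j$ standard ones. Hence each $e\in E_p$ extends uniquely to an equivariant map $e:A_p\to T_pM$. The group $U(\ker s_p)$ fixes $p$ and acts trivially on $E_p$.
\item[(c)] We have $1\leq j\leq d-7$. The normal space of $Gp$ contains $j-(d-l)\leq l-7$ standard representations.
\item[(d)] If $v\in\ker s_p$ and $e\in E_p$, then $e(v)$ is tangent to $N$ and $\nabla_{e(v)}s=ev^*$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The algebra $\fr g_p$ contains $\fr b$ and all $u\wedge v$ with $u\in A_0$, $v\in\ker s_p$. These generate the Lie algebra of $G(A_p)$.

Under this block, $\fr g$ is the sum of the stabilizer of $A_p$ and the span $\fr p$ of the elements $u\wedge w$ with $u\in A_p$, $w\perp A_p$. The first summand contains no standard representation, and $\fr p$ is a sum of $d-l$ of them. Each irreducible submodule of $\fr p$ has the form $\{u\wedge w~|~u\in A_p\}$ with $w\neq0$. It is not contained in $\fr g_p$, because $s_p(w)\neq0$. So $\fr g_p$ lies in the first summand.

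(b) Take orthonormal $u_1,\dots,u_4\in A_0$ and put $\xi=u_1\wedge u_2$, $\xi'=u_3\wedge u_4$. From the $B$-module structure, $\xi\xi'=0$ and $\xi^3=-\xi$ on $T_pM$. By conjugation the same holds for every orthonormal 4-frame in $A_p$.

Let $\mu=(\mu_1,\mu_2,\dots)$ be a weight of $T_pM$. If $\K=\R$, these identities give $\mu_a\mu_b=0$ for $a\neq b$, and $|\mu_a|\leq1$. If $\K=\mathbb C$, a diagonal matrix whose nonzero entries are one $i$ and one $-i$ has the form $u_1\wedge u_2$. So for distinct indices,
\[(\mu_a-\mu_b)(\mu_{a'}-\mu_{b'})=0,\qquad|\mu_a-\mu_b|\leq1.\]
If $\K=\mathbb H$, the same holds with arbitrary signs in place of the minus signs. In each case $\mu$ is zero or a weight of the complexified standard representation. Thus only trivial and standard summands occur, and restriction to $B$ counts the latter. Finally, $Q\cap G(A_p)$ maps onto $U(\ker s_p)$, and it fixes each $e$ because the extension of $e$ is equivariant.

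(c) By the proof of (a), the tangent space of $Gp$ contains exactly $d-l$ standard representations. At $p_0$ the normal space contains none and $l\geq7$, so $j\leq d-7$. If $j=0$, then $G$ fixes the principal point $p_0$ and acts trivially. The rest follows from (b).

(d) The vector $\tau=e(v)$ is fixed by $B$, so it is tangent to $N$. Let $u\in A_0$. For $w\in\ker s_p$, the field $X_{u\wedge w}$ vanishes at $p$, and its derivative is the isotropy representation:
\[\nabla_\tau X_{u\wedge w}=e\big((u\wedge w)v\big)=e(uw^*v).\]
This says $\nabla_\tau s(w)=e\,(v^*w)$. For $w\perp A_p$, choose $g\in G(A_p)$ with $gu=u$ and $gv=-v$. Then $g$ preserves $X_{u\wedge w}$ and reverses $\tau$, so it reverses $\nabla_\tau X_{u\wedge w}$. But this vector is $e'(u)$ for $e'=\nabla_\tau s(w)$, so $g$ fixes it. Hence it vanishes.
\end{proof}

\subsection{Obtuse gradients}

For $v\in D$, consider the function $f_v=\frac12|s(v)|^2$ on $N$. Curvature enters the proof of Theorem \ref{thm block} only through parts (a) and (b) below.

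\begin{lem}\label{lem curvature}
Let $p\in N$, $\tau\in T_pN$ and $v,w\in D$.
\begin{itemize}
\item[(a)] If $v^*w=0$ and $s_p(v),s_p(w)$ are nonzero, then $\lr{\nabla f_v,\nabla f_w}<0$ at $p$.
\item[(b)] If $\tau\neq0$, $s_p(v)\neq0$ and $\nabla_\tau s(v)=0$, then $\operatorname{Hess}f_v(\tau,\tau)<0$.
\item[(c)] If $\tau$ is orthogonal to the Killing field of $v\wedge w\in\fr u(D)$ on $N$, then the real inner products $\lr{\nabla_\tau s(v),s(w)}$ and $\lr{s(v),\nabla_\tau s(w)}$ are equal.
\end{itemize}
\end{lem}

\begin{proof}
(a) Take orthonormal $u,u'\in A_0$. The fields $X=X_{u\wedge v}$ and $Y=X_{u'\wedge w}$ commute. Choose $\beta,\beta'\in B$ sending $(u,u')$ to $(-u,u')$ and $(u,-u')$, respectively. Since $\beta$ reverses $X$ and preserves $Y$, the nonzero vectors $X(p)$ and $Y(p)$ are orthogonal.

The vector $\nabla_XY(p)$ is reversed by $\beta$ and $\beta'$, and is fixed by the stabilizer of $(u,u')$ in $B$. No nonzero vector in the trivial or the standard representation has these properties. Hence $\nabla_XY(p)=0$.

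Next, $\nabla_XX$ is minus the gradient of $\frac12|X|^2$ on $M$. This function is invariant under the elements of $B$ sending $u$ to $\pm u$, and these have no common nonzero fixed vector in $A_0$. So the gradient at $p$ is tangent to $N$, and $\nabla_XX(p)=-\nabla f_v$. Likewise $\nabla_YY(p)=-\nabla f_w$. Now \eqref{eq commuting} gives
\[\lr{\nabla f_v,\nabla f_w}=-\lr{R(X,Y)Y,X}<0.\]

(b) The field $X$ is a Jacobi field along the geodesics of $N$, and is normal to $N$. Therefore $\operatorname{Hess}f_v(\tau,\tau)=|\nabla_\tau X|^2-\lr{R(X,\tau)\tau,X}<0$.

(c) Put $X'=X_{u\wedge w}$. Since both fields are Killing,
\[\lr{\nabla_\tau X,X'}-\lr{X,\nabla_\tau X'}=\lr{[X,X'],\tau}.\]
The bracket $[u\wedge v,u\wedge w]$ lies in the Lie algebra of $Q$, and its image in $\fr u(D)$ is $-v\wedge w$. So the right side vanishes.
\end{proof}

\subsection{The submersion}

Put $U=U(\K^j)$ and $V=\Hom_\K(D,\K^j)$, with inner product $\operatorname{Re}\tr(T^*T')$. Let $P$ be the bundle of unitary frames $\varphi:\K^j\to E_p$, on which $a\in U$ acts by $\varphi\mapsto\varphi a^{-1}$. Setting $\hat s(\varphi)=\varphi^{-1}s_p$, we obtain a diagram
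\begin{equation}\label{diagram}
\begin{xy}\xymatrix{U\ar@{.}[r]&P\ar[d]^{\pi}\ar[r]^{\hat s}&V\\&N&}\end{xy}
\end{equation}
The map $\hat s$ is equivariant for $\Gamma=U(D)\times U\times C$, where $(g,a,c)$ acts on $V$ by $y\mapsto ayg^{-1}$.

\begin{prop}\label{prop submersion}
Let $\varphi\in P$, $p=\pi(\varphi)$ and $y=\hat s(\varphi)$. Suppose that $T\in V$ is nonzero and orthogonal to the image of $d\hat s_\varphi$. Then there are orthonormal vectors $v_a\in(\ker y)^\perp$ and nonzero real numbers $\lambda_a$, all of the same sign, such that
\[T=\sum_a\lambda_a\,yv_av_a^*,\qquad\sum_a\lambda_a\nabla f_{v_a}(p)=0.\]
Consequently $\hat s$ is a submersion along $\hat s^{-1}(0)$, and $\hat s/|\hat s|$ is a submersion from the complement of $\hat s^{-1}(0)$ to $S(V)$.
\end{prop}

\begin{proof}
Identify $E_p$ with $\K^j$ by $\varphi$. The image of $d\hat s_\varphi$ is spanned by the elements $\xi y$ with $\xi\in\fr u(\K^j)$ and the elements $\nabla_\tau s$ with $\tau\in T_pN$. Orthogonality to the former says that $yT^*=Ty^*$. By Lemma \ref{lem local}(d), $T$ vanishes on $\ker y$.

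If $e$ is orthogonal to the image of $y$, then $yT^*e=Ty^*e=0$. So $T^*e$ lies in both $\ker y$ and $(\ker y)^\perp$, and is zero. Thus the image of $T$ lies in that of $y$, and $T=y\Lambda$ for an endomorphism $\Lambda$ of $(\ker y)^\perp$. The identity $yT^*=Ty^*$ shows that $\Lambda$ is Hermitian.

Let $v_a$ be orthonormal eigenvectors for the nonzero eigenvalues $\lambda_a$ of $\Lambda$. Then $0=\lr{T,\nabla_\tau s}=\sum_a\lambda_a\,df_{v_a}(\tau)$ for every $\tau$. If both signs occurred, we would have
\[\sum_{\lambda_a>0}\lambda_a\nabla f_{v_a}=\sum_{\lambda_b<0}|\lambda_b|\nabla f_{v_b}.\]
This is impossible, because the two sides have negative inner product by Lemma \ref{lem curvature}(a).

If $y=0$, no such $T$ exists. If $y\neq0$, then $\lr{T,y}=\sum\lambda_a|yv_a|^2\neq0$ for every such $T$. Hence the image of $d\hat s_\varphi$ and $y$ together span $V$.
\end{proof}

\section{Recognizing the Manifold}

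We now show that the submersion is a product and identify its fiber. This determines $N$, and $N$ in turn determines $M$.

Write $P_0=\hat s^{-1}(0)$, which may be empty, and $t=|\hat s|$. By Proposition \ref{prop submersion}, radial transport for an invariant connection gives a $\Gamma$-equivariant identification
\begin{equation}\label{eq collar}
\{t<4\delta\}\cong P_0\times\{y\in V~|~|y|<4\delta\}
\end{equation}
for some $\delta>0$, under which $\hat s$ is the second projection. The group $U(D)$ acts trivially on $P_0$ by Lemma \ref{lem local}(b). It follows that
\[\tilde P=\{(\varphi,y)\in P\times S(V)~|~\hat s(\varphi)\in[0,\infty)y\}\]
is a compact manifold with boundary $P_0\times S(V)$, and that $\tilde P\to S(V)$ is a $\Gamma$-equivariant fiber bundle. Its fibers $Z_y=\hat s^{-1}([0,\infty)y)$ all have the collar $P_0\times[0,4\delta)$, with second coordinate $t$.

Regard $\K^j$ as a subspace of $D$, so that $U\subset U(D)$. Let $\Pi\in V$ be the orthogonal projection and put $o=\Pi/\sqrt j$. The diagonal copy of $U$ in $U(D)\times U$ fixes $o$. We let $U$ act on $Z=Z_o$ through this diagonal copy.

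\begin{prop}\label{prop product}
There is a $\Gamma$-equivariant isomorphism $\tilde P\cong Z\times S(V)$ of bundles over $S(V)$ which agrees with the collar coordinates near the boundary. Here $U(D)$ acts only on $S(V)$, $C$ acts only on $Z$, and $U$ acts on both.
\end{prop}

\begin{proof}
We first construct a smooth map $\iota$ from $\tilde P$ to an orthogonal representation of $U\times C$ which is $U(D)$-invariant, is $U\times C$-equivariant, and embeds each fiber.

Over a tube around the $\Gamma$-orbit of $y$, the bundle is $\Gamma\times_{\Gamma_y}(\mathcal S\times Z_y)$, where $\mathcal S$ is a slice. The group $\Gamma_y\cap U(D)=U(\ker y)$ acts trivially on $Z_y$, by Lemma \ref{lem local}(b). So the image $\bar\Gamma_y$ of $\Gamma_y$ in $U\times C$ acts on $Z_y$, and there is a map
\[\Gamma\times_{\Gamma_y}(\mathcal S\times Z_y)\to(U\times C)\times_{\bar\Gamma_y}Z_y\]
which forgets $\mathcal S$ and $U(D)$. It embeds each fiber. Embed its target equivariantly in a representation. Cover $S(V)$ by finitely many tubes, multiply these maps by invariant bump functions on $S(V)$, and take their direct sum. This gives a map $\iota_1$ with the required properties.

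To normalize it near the boundary, choose an equivariant embedding $\iota_0$ of $P_0$ in a representation of $U\times C$, and put
\[\iota=\big(t,\ \chi_0(t)\iota_0,\ \chi_1(t)\iota_1\big).\]
Here $\chi_0$ is $1$ for $t\leq3\delta$ and has support in $t<4\delta$, while $\chi_1$ is $0$ for $t\leq\delta$ and $1$ for $t\geq2\delta$.

The images $R_y=\iota(Z_y)$ form a smooth family of compact $C$-invariant submanifolds, which all coincide for $t\leq\delta$. We have $R_{ay}=aR_y$ for $a\in U$. Moreover $R_y$ depends only on $yy^*$, since $yy^*$ determines the $U(D)$-orbit of $y$. Define
\[y(r)=\Big((1-r)yy^*+\frac rj\,\mathrm{id}\Big)^{1/2}\Pi\in S(V),\qquad0\leq r\leq1.\]
This is continuous in $(y,r)$ and smooth for $r>0$. We have $R_{y(0)}=R_y$ and $y(1)=o$. The submanifold $R_{y(r)}$ is unchanged when $U(D)$ acts on $y$, and is moved by $a$ when $a\in U$ acts on $y$.

For small $\varepsilon>0$, the submanifold $R_{y(\varepsilon)}$ is $C^1$-close to $R_y$, uniformly in $y$. Nearest point projection is then a diffeomorphism $R_y\to R_{y(\varepsilon)}$. It depends smoothly on $y$, since both families do. For $\varepsilon\leq r\leq1$, follow the flow whose velocity is the normal velocity of the smooth family $R_{y(r)}$. The composition is a diffeomorphism $R_y\to R_o$ depending smoothly on $y$. Both steps commute with isometries and are the identity near the boundary, which proves the proposition.
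\end{proof}

\begin{prop}\label{prop fixed set}
There are a closed subgroup $\hat L\subset U\times C$ projecting onto $C$, and an orthogonal representation $W$ of $\hat L$, with the following properties. The group $L=\hat L\cap U$ acts freely on $S(W\oplus V)$, and there is a $U(D)\times C$-equivariant diffeomorphism
\[\psi:N\to S(W\oplus V)/L,\]
where $C$ acts as $\hat L/L$. If $\psi(p)=[w,y]$, then $\ker s_p=\ker y$.
\end{prop}

\begin{proof}
We show that each critical $U$-orbit of $t$ on $Z$ is a nondegenerate local maximum. There are no critical points in the collar. On the interior of $Z$, the frame is determined by $s$, so $\pi$ embeds this interior in $N$, equivariantly for $U\subset U(D)$. On its image,
\begin{equation}\label{eq gram}
\lr{s(v),s(w)}=\frac{t^2}j\lr{v,w},\qquad v,w\in\K^j.
\end{equation}

Let $\varphi$ be a critical point and $p=\pi(\varphi)$. Then $d\hat s_\varphi$ is not onto, since a vector mapping to $o$ would be tangent to $Z$ and would increase $t$. Proposition \ref{prop submersion} gives a function
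\[f=\sum_a\lambda_af_{v_a},\qquad\lambda_a>0,\quad v_a\in\K^j,\]
which is critical at $p$ as a function on $N$. By \eqref{eq gram}, its restriction to $Z$ is a positive multiple of $t^2$.

Let $\tau\neq0$ be tangent to $\pi(Z)$ at $p$ and orthogonal to the $U$-orbit. The real bilinear form $\lr{\nabla_\tau s(v),s(w)}$ on $\K^j$ is skew by \eqref{eq gram}, because $dt(\tau)=0$. It is symmetric by Lemma \ref{lem curvature}(c). So it vanishes. Since $s_p(\K^j)=E_p$, we get $\nabla_\tau s(v)=0$ for all $v\in\K^j$. Lemma \ref{lem curvature}(b) now gives $\operatorname{Hess}f(\tau,\tau)<0$. As $f$ is critical on $N$, this is also the Hessian of its restriction to $Z$. The claim follows.

By Proposition \ref{prop product} and the connectedness of $N$, the space $Z/U$ is connected. The basins of attraction of the critical orbits under an invariant upward gradient flow are open and disjoint, and they cover $Z$. So there is exactly one critical $U$-orbit, and it is $C$-invariant. Let $\hat L$ be the stabilizer in $U\times C$ of one of its points and let $W$ be the normal space there. Then $\hat L$ projects onto $C$.

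Use the equivariant Morse lemma and an invariant gradient-like field which equals $\partial_t$ near the boundary. They identify the interior of $Z$ with
\[(U\times C)\times_{\hat L}\{|w|<1\}=U\times_L\{|w|<1\}.\]
If $W\neq0$, then $P_0\cong U\times_LS(W)$, and we can choose the radial parameter so that near the boundary the collar coordinates of $[a,w]$ are $\big([a,w/|w|],\sqrt{1-|w|^2}\big)$. If $W=0$, then $P_0$ is empty.

Define a map $U\times_LS(W\oplus V)\to P$ by
\[[a,(w,y)]\mapsto\big([a,w],\,ay/|y|\big)\in Z\times S(V)\qquad(y\neq0).\]
Near $y=0$ it reads $[a,(w,y)]\mapsto([a,w/|w|],ay)$ in the coordinates \eqref{eq collar}. Hence it extends to a $\Gamma$-equivariant diffeomorphism. The group $U$ acts freely on $P$, so $L$ acts freely on $S(W\oplus V)$. Dividing by $U$ gives $\psi$. The last assertion holds because $\hat s$ is a positive multiple of $ay$.
\end{proof}

To pass from $N$ to $M$ we need a smoothness criterion.

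\begin{lem}\label{lem smooth}
Let $i\leq l-7$, and let $G(\K^l)$ act on $(\K^l)^i\times\R^m$, trivially on the second factor. Let $h$ be an equivariant map from a ball around the origin to a sum of trivial and standard representations. If $h$ is smooth on $(\K^{l-5})^i\times\R^m$, then it is smooth near the origin.
\end{lem}

\begin{proof}
A component of $h$ with values in $\K^l$ can be replaced by the invariant function $\lr{h(Y,z),v}$, where $v\in\K^l$ is one more vector variable. So it is enough to treat an invariant real function of $i+1$ vectors and $z\in\R^m$.

Since $i+1<l-5$, the groups $G(\K^{l-5})$ and $U(\K^{l-5})$ have the same orbits on $(\K^{l-5})^{i+1}$. The invariant polynomials of $U(\K^{l-5})$ are generated by the real components of the Hermitian products of the vectors \cite{We}. By Schwarz's theorem \cite{Sc}, a smooth invariant function on a representation of a compact group is a smooth function of the generating polynomials. So, near the origin, the restriction of our function to $(\K^{l-5})^{i+1}\times\R^m$ is a smooth function of $z$ and the Hermitian products. Every $G(\K^l)$-orbit meets this subspace. The same formula therefore holds on a full neighborhood of the origin.
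\end{proof}

\begin{proof}[Proof of Theorem \ref{thm block}]
Let $M'$ be the manifold \eqref{eq model}, with $j$, $L$ and $W$ as above. The action of $L$ on the sphere is free, since it is free on $S(W)$ and on $S(\K^j)$. We regard $N'=S(W\oplus V)/L$ as the set of $[w,y]\in M'$ with $y|_{A_0}=0$. It is a component of the fixed point set of $B$, and it meets every $G$-orbit. If $\psi(p)=[w,y]$, then the kernel of $y$ in $\K^d$ is $A_p$.

We claim that
\begin{equation}\label{eq supports}
p\in N,\ g\in G,\ gp\in N\quad\Longrightarrow\quad gA_p=A_{gp}.
\end{equation}
Put $A'=g^{-1}A_{gp}$. By Lemma \ref{lem local}(a), the Lie algebras of $G(A_p)$ and $G(A')$ are simple ideals of $\fr g_p$. If $A'\neq A_p$ they commute, and so $A'\perp A_p$. Then $G(A')\subset U(D)$ fixes $\psi(p)=[w,y]$, which gives $yh^{-1}\in Ly$ for all $h\in G(A')$. But $y$ is injective on $A'$. Hence $\dim G(A')\leq\dim L\leq3$, a contradiction. This proves \eqref{eq supports}. The corresponding statement for $N'\subset M'$ is immediate from the description by kernels.

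In the situation of \eqref{eq supports}, choose $\beta\in G(A_p)$ taking $g^{-1}A_0$ to $A_0$. Then $g=q\beta$ with $q\in Q$, and $\beta$ fixes both $p$ and $\psi(p)$. Therefore
\[g\psi(p)=q\psi(p)=\psi(qp)=\psi(gp).\]
So $\Psi(gp)=g\psi(p)$ is a well-defined $G\times C$-equivariant map $M\to M'$. The same argument applied to $\psi^{-1}$ gives an inverse. Both maps are continuous, because $G\times N\to M$ and $G\times N'\to M'$ are quotient maps.

Let $p\in N$ and $l=\dim_\K A_p$. By Lemma \ref{lem local}(b) and (c), a slice at $p$ is a ball in $(A_p)^i\times\R^m$ with $i\leq l-7$. Its $B$-fixed part lies in $N$, where $\Psi=\psi$ is smooth. A neighborhood of $\psi(p)$ is $G(A_p)$-equivariantly a ball in a sum of trivial representations and $j$ standard ones. By Lemma \ref{lem smooth}, $\Psi$ is smooth on a smaller slice, and hence near $Gp$.

The tangent space of the orbit of $\psi(p)$ also contains $d-l$ standard representations, because its isotropy group preserves $A_p$. So a slice at $\psi(p)$ has the same number $i$ of standard summands, and the same argument shows that $\Psi^{-1}$ is smooth.
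\end{proof}

\section{Finding Blocks}\label{sec blocks}

Here we prove Theorem \ref{thm large}. In this section
\[\fr g=\fr z\oplus\fr g_1\oplus\dots\oplus\fr g_N\]
is the Lie algebra of $I$, split into its center and simple ideals, and $H$ is the isotropy group of a principal point $p$. Its Lie algebra $\fr h$ contains no nonzero ideal of $\fr g$.

It suffices to find a classical ideal $\fr g_i$ with a block of size 7 contained in $\fr h$. Indeed, the corresponding group $Spin(d)$, $SU(d)$ or $Sp(d)$ then acts nontrivially with such a block in its principal isotropy group. In the first case the action descends to $SO(d)$, because the kernel of the covering lies in every block. Theorem \ref{thm block} then applies, with $C$ generated by the remaining ideals.

\subsection{Large dimension of the group}

This case is pure Lie theory, in the spirit of \cite{HH}. We use the following consequence of the classification of maximal subalgebras \cite{BS,Dy}: a proper subalgebra of a compact simple Lie algebra has at most three quarters of its dimension, unless the algebra is classical and the subalgebra is reducible on $\K^d$.

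\begin{lem}\label{lem large subalgebra}
Let $\fr k$ be a proper subalgebra of a compact simple Lie algebra $\fr s$, with $5\dim(\fr s/\fr k)<\dim\fr s$. Then $\fr s$ is classical and $\fr k$ contains a block of size $7$.
\end{lem}

\begin{proof}
The algebra $\fr s$ is classical and $\fr k$ is reducible. Split $\K^d$ into irreducible summands, let $l<d$ be the largest of their dimensions, and put $\kappa=\dim_\R\K$. Counting matrix entries between distinct summands,
\[\dim(\fr s/\fr k)\geq\kappa\max\big\{d-1,\ \tfrac12d(d-l)\big\},\qquad\dim\fr s\leq\tfrac14\kappa\,d(2d+1).\]
These give $d\geq9$ and $l>(8d-1)/10>7$.

Let $\fr s_l$ be the block of the largest summand. The projection of $\fr k$ to $\fr s_l$ is irreducible. If it were proper, we would have
\[\dim(\fr s/\fr k)\geq\kappa\,l(d-l)+\tfrac14\dim\fr s_l\geq\tfrac14\dim\fr s,\]
contrary to the hypothesis. So $\fr k$ has an ideal that projects isomorphically onto $\fr s_l$. The complementary ideal $\fr u(\K^{d-l})$ of the stabilizer of the summand has smaller dimension than $\fr s_l$. Hence this ideal of $\fr k$ is $\fr s_l$ itself.
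\end{proof}

\begin{proof}[Proof of Theorem \ref{thm large}, case (a)]
Put $\fr h_i=\fr h\cap\fr g_i$ and write $\fr h=\fr a\oplus\bigoplus_i\fr h_i$ as a sum of ideals. Let $\bar{\fr h}_i$ be the projection of $\fr h$ to $\fr g_i$. Let $s_i$ and $z_i$ be the dimensions of the images in $\bar{\fr h}_i/\fr h_i$ of the semisimple part and of the center of $\fr a$.

Each simple ideal of $\fr a$ projects nontrivially to at least two of the $\fr g_i$. Also $\fr a$ injects into $\bigoplus_i\bar{\fr h}_i/\fr h_i$, because $\fr h\cap\fr z=0$. So $\dim\fr a\leq\sum_i(s_i/2+z_i)$. The center of $\bar{\fr h}_i$ acts faithfully on $\fr g_i/\bar{\fr h}_i$, and so $\dim(\fr g_i/\fr h_i)\geq s_i+2z_i$. Therefore
\[n\geq\dim(\fr g/\fr h)\geq\dim\fr z+\frac12\sum_i\dim(\fr g_i/\fr h_i).\]
If $\dim\fr g>10n$, then $\dim\fr g_i>5\dim(\fr g_i/\fr h_i)$ for some $i$, and Lemma \ref{lem large subalgebra} applies.
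\end{proof}

\subsection{Small cohomogeneity}

We start with the known bound
\begin{equation}\label{eq corank}
r:=\rank I-\rank H\leq c+1
\end{equation}
(compare \cite{Pu,Wi}), whose proof is short. A torus acting isometrically on a closed positively curved manifold has an orbit of dimension at most one \cite{GS1}. So some isotropy group has corank at most one in $I$, and its slice representation has cohomogeneity $c$. In a nonzero representation, the stabilizer of a unit vector in a real weight space has corank at most one. Its slice representation in the unit sphere has cohomogeneity one less, and the same principal isotropy group. After $c$ such steps we arrive at $H$.

\begin{proof}[Proof of Theorem \ref{thm large}, cases (b) and (c)]
Choose maximal tori $T_H\subset H$ and $T\supset T_H$ of $I$. For an ideal $\fr{su}(m)$ or $\fr{sp}(m)$ with $m\geq2$, or $\fr{so}(2m)$ or $\fr{so}(2m+1)$ with $m\geq4$, call each of the $m$ usual weight coordinates a \emph{site}. Call its roots of the form $\pm\epsilon_a\pm\epsilon_b$ with $a\neq b$ \emph{admissible}. Each remaining simple ideal is exceptional or $\fr{so}(7)$. It counts as a single site, and all its roots are admissible. A linear combination of roots has a \emph{support}, the set of sites at which it is nonzero. The support of a root has at most two elements.

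Consider all roots and differences of two roots that vanish on $\fr t_H$. They span a space of dimension at most $r$, so the union $\Sigma_0$ of their supports has at most $4r$ elements.

Let $\alpha$ be an admissible root whose support misses $\Sigma_0$. Then $\alpha$ does not vanish on $\fr t_H$. A root with the same restriction to $\fr t_H$ agrees with $\alpha$ on the support of $\alpha$, and hence equals $\alpha$. Thus the real root plane $\fr g_\alpha$ is an irreducible $T_H$-module and a full isotypic component of $\fr g$. It is either contained in $\fr h$ or maps isomorphically to a full isotypic component of $T_pM$. In the second case call $\alpha$ \emph{moving}. Then, for a fixed bi-invariant inner product $b$ on $\fr g$ and some $\lambda_\alpha>0$,
\begin{equation}\label{eq eigen}
\lr{X_\xi(p),X_\zeta(p)}=\lambda_\alpha\,b(\xi,\zeta)\qquad(\xi\in\fr g_\alpha,\ \zeta\in\fr g).
\end{equation}

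Let $\alpha$ and $\beta$ be moving roots with disjoint supports. Let $X$ and $Y$ be the Killing fields of nonzero elements of $\fr g_\alpha$ and $\fr g_\beta$. They commute, and are independent at $p$. For a third Killing field $X'$, the Koszul formula reads
\[2\lr{\nabla_XY,X'}=\lr{[X,Y],X'}+\lr{[X,X'],Y}+\lr{X,[Y,X']}.\]
By \eqref{eq eigen} and the invariance of $b$, each term vanishes at $p$. The same is true with $Y$ replaced by $X$. So $\nabla_XY$, $\nabla_XX$ and $\nabla_YY$ are normal to the orbit at $p$.

The second fundamental form of the orbit is $T_H$-invariant and takes values in a trivial representation. It therefore vanishes on a pair of inequivalent irreducible modules, and $\nabla_XY(p)=0$. By \eqref{eq commuting}, the normal vectors $\nabla_XX(p)$ and $\nabla_YY(p)$ have negative inner product.

A Euclidean space of dimension $c$ contains at most $c+1$ vectors with pairwise negative inner products. So a maximal family of moving roots with disjoint supports has at most $c+1$ members. Let $\Sigma$ be the union of $\Sigma_0$ and their supports. By \eqref{eq corank},
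\[\sigma:=|\Sigma|\leq6(c+1),\]
and $\fr g_\alpha\subset\fr h$ for every admissible root $\alpha$ whose support misses $\Sigma$.

Suppose that $\fr h$ contains no block of size 7 of any classical ideal. The admissible root planes on $q\geq2$ coordinates generate a block $\fr{su}(q)$, $\fr{sp}(q)$ or $\fr{so}(2q)$. Hence each ideal has at most 6 sites outside $\Sigma$. Each ideal $\fr g_i$ also has a number $\sigma_i\geq1$ of sites in $\Sigma$: otherwise $\fr h$ would contain $\fr g_i$, or a block $\fr{so}(2m)$ with $m\geq4$.

An ideal with $m\leq\sigma_i+6$ coordinates has dimension at most $m(2m+1)$. An ideal counted as a single site has rank at most 8 and dimension at most 248. In all cases
\[\rank\fr g_i\leq8\sigma_i,\qquad\dim\fr g_i\leq2\sigma_i^2+246\sigma_i.\]
Finally $\dim\fr z\leq r\leq c+1$, because $\fr z\cap\fr t_H=0$. Summing, we get $\rank I\leq49(c+1)$ and
\[n\leq c+\dim I\leq2c+1+2\sigma^2+246\sigma<72(c+1)(c+22).\]
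This contradicts both (b) and (c).
\end{proof}

\section{Exotic Spheres and the Kervaire Models}

Theorem \ref{thm large} bounds the symmetry of every positively curved metric on an exotic sphere.

\begin{cor}
For a positively curved metric on an exotic $n$-sphere, the isometry group has dimension at most $10n$, and its cohomogeneity $c$ satisfies $72(c+1)(c+22)>n$. The same holds for any closed simply connected positively curved $n$-manifold that is not diffeomorphic to $S^n$, $\mathbb CP^{n/2}$ or $\mathbb HP^{n/4}$.
\end{cor}

Without curvature no such bounds hold. For odd $m$, the Kervaire sphere $\Sigma^{2m-1}$ is obtained from two copies of $D^m\times S^{m-1}$ by a gluing that is equivariant for the diagonal action of $O(m)$; see \cite{Br} and \cite[Section 4]{Sp}. This action has cohomogeneity two, and the dimension of the group is quadratic in that of the sphere. Every isotropy group contains the stabilizer of two vectors in $\R^m$.

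Let $SO(d)$, $SU(d)$ or $Sp(d)$ act through a standard inclusion $\K^d\subset\R^m$. Then every point is fixed by a block of size $d-2$, and Theorem \ref{thm block} gives the following.

\begin{cor}\label{cor Kervaire}
If the Kervaire sphere $\Sigma^{2m-1}$ is exotic, it has no positively curved metric invariant under a standard subgroup $SO(9)$, $SU(9)$ or $Sp(9)$ of $O(m)$.
\end{cor}

Obstructions for the cohomogeneity one action of $SO(2)\times SO(m)$ were found in \cite{BH,GVWZ}. Corollary \ref{cor Kervaire} concerns three fixed groups, whose cohomogeneity grows with the dimension. It shows in particular that the $O(m)$ and $U(k)$ models of \cite{Sp}, for $m,k\geq9$, carry no invariant positively curved metric when they are exotic. So the construction of \cite{HLY} has no equivariant analogue for these groups. The exotic Kervaire 9-sphere is positively curved \cite{CDNZ}, and our results say nothing against metrics with little symmetry on the higher ones.

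\end{document}
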